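\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Blowup for Radial Wave Maps with Arbitrarily Small Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that radially symmetric wave maps from $\R^{1+d}$ into the round sphere $\bS^2$ or the hyperbolic plane $\bH^2$ can blow up in finite time from smooth data without ever leaving a prescribed geodesic ball, however small, provided that $d$ is large enough. The same holds for every non-flat locally symmetric target. Thus radial symmetry and a convex range, each of which guarantees regularity in the energy critical dimension, fail to do so in high dimensions even when imposed together. The solutions are self-similar up to a rapid rotation of the target and are sustained by a single four-wave resonance. The proof combines uniform asymptotics for the profile equation in the complex domain with the Leray--Schauder degree.
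\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $N$ be a Riemannian manifold. A map $\phi \colon I \times \R^d \to N$ is a wave map if
\begin{equation*} \tag{WM}
 \mathbf{D}^\alpha \partial_\alpha \phi = 0,
\end{equation*}
where $\mathbf{D}$ is the pullback of the Levi-Civita connection and indices refer to the Minkowski metric of signature $(-,+,\ldots,+)$. We say that $\phi$ is radial if it depends only on $t$ and $r = |x|$. Initial data $(\phi, \partial_t \phi)|_{t=0}$ will be called classical if they are smooth and equal to $(p,0)$ outside a compact set, for some $p \in N$. The conserved energy is critical for the scaling of (WM) when $d = 2$ and supercritical when $d \geq 3$.

\medskip

We make the following local assumption on the target at a point $p \in N$.
\begin{itemize}
 \item[(H)] There is a totally geodesic isometric immersion into $N$, sending $0$ to $p$, of a disk centered at $0 \in \C$ with metric $\Lambda(|u|^2) |du|^2$, where $\Lambda > 0$ is real analytic and $\Lambda'(0) \neq 0$.
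\end{itemize}
The condition $\Lambda'(0) \neq 0$ says that the disk has non-zero curvature at its center. Assumption (H) holds at every point of $\bS^m$ and $\bH^m$ for $m \geq 2$. It also holds at every point of any non-flat locally symmetric space, since such a space has a totally geodesic surface of non-zero constant curvature through each point.

\begin{thm} \label{thm:main}
Let $(N,p)$ satisfy {\rm (H)}. For every $\varepsilon > 0$ there exists $d_0$ such that in every dimension $d \geq d_0$ there is a smooth radial wave map $\phi \colon [0,1) \times \R^d \to N$ with classical initial data satisfying
\[
 \sup_{[0,1) \times \R^d} \operatorname{dist}(\phi, p) < \varepsilon
 \qquad \text{and} \qquad
 |\partial_t \phi(t,0)| = \frac{c}{1-t}
\]
for some $c > 0$. In the coordinate $u$ of {\rm (H)} and for $r \leq 1-t$, it has the form
\begin{equation} \label{equ:ansatz}
 u(t,r) = (1-t)^{i\nu} \, U\Bigl( \frac{\nu r^2}{2d(1-t)^2} \Bigr),
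\end{equation}
where $\nu > 0$ and $U$ is analytic with $U(0) \neq 0$.
\end{thm}

In particular, $\phi(t,0)$ runs infinitely often around a small circle as $t \to 1$. By rescaling, the energy can be made arbitrarily small. The dimension $d_0$ is not explicit and depends on $\varepsilon$. We do not decide whether, in a fixed dimension, some sufficiently small range forces regularity, and our method does not apply in low dimensions.

\subsection{History and motivation}

In dimension $d = 2$, two quite different hypotheses exclude singularities at all energies. The first is radial symmetry. Christodoulou and Tahvildar-Zadeh~\cite{CTZ} proved global regularity of radial wave maps under a convexity condition on the target. Struwe then treated the sphere~\cite{Struwe1} and all compact targets~\cite{Struwe2}. The second hypothesis is that the range lies in a small geodesic ball. By the work of Sterbenz and Tataru~\cite{ST}, a singularity produces a non-constant harmonic sphere, and a convex ball contains none. For harmonic maps, the second hypothesis implies regularity in every dimension, with a radius that depends only on the target. This is the theorem of Hildebrandt, Kaul and Widman~\cite{HKW}. It is natural to ask whether either hypothesis retains its force for supercritical wave maps.

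The classical supercritical singularities are corotational and self-similar, and the target has the same dimension $d$ as space. They were found by Shatah~\cite{Shatah} for $\bS^3$ and by Cazenave, Shatah and Tahvildar-Zadeh~\cite{CST} for other rotationally symmetric targets, including convex and negatively curved ones. Further negatively curved examples are due to Donninger and Glogi\'c~\cite{DG} and to Wei~\cite{Wei}. Their metrics are specially designed and do not have constant curvature. As regards the size of the range, the closest earlier result is the explicit solution of Bizo\'n and Biernat~\cite{BB}, which maps the backward light cone into a ball of radius $O(d^{-1/2})$ in $\bS^d$. There the target changes with $d$.

These constructions have no radial counterpart. A radial self-similar wave map corresponds, inside the light cone, to a radial harmonic map from hyperbolic space, and such a map is constant if it is regular at the center. Theorem~\ref{thm:main} shows that the radial regularity theory for the sphere nevertheless fails in high dimensions. It also shows that the Hildebrandt--Kaul--Widman theorem has no analogue for wave maps, even for radial maps into $\bS^2$ or $\bH^2$.

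\medskip

Self-similarity up to an isometry of the target is a known ansatz. It was used numerically by Hirschmann and Eardley~\cite{HE} for self-gravitating sigma models. Rotating profiles are also the starting point of the computer-assisted construction of Cadiot, Ionescu and Palasek~\cite{CIP} for the defocusing wave equation. Expansions in $1/d$ have been used formally in the study of gravitational collapse, see~\cite{RW, EEG}. Our technical tools are classical: Poincar\'e normal forms, passage through resonance~\cite{Kevorkian}, Langer's treatment of turning points~\cite{Olver} and degree theory~\cite{Deimling}.

\subsection{Overview of the proof of Theorem~\ref{thm:main}}

In the variable $s = r^2/(2d)$ the radial Laplacian is $\partial_s + \frac{2s}{d} \partial_s^2$. As $d \to \infty$, the two singular points of the equation for $U(\xi)$, which correspond to the axis and to the light cone, therefore merge into an irregular singular point at $\xi = 0$. We look for a solution of the limit equation that is holomorphic on a domain $D \subset \C$ containing this point. In a space of holomorphic functions on $D$, a large finite $d$ is then a regular perturbation.

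\medskip

\noindent {\it The resonance.} We take $\nu$ large and $U(0) = a \nu^{-1/4}$. On the imaginary axis $\xi = iy$, the linear equation has a slow and a fast oscillatory mode, which meet at a turning point $y = \frac18$. Regularity at $0$ selects the slow mode. Boundedness beyond the turning point requires both modes, in a definite ratio. For the linear equation these demands are incompatible. The cubic term, however, resonates with the fast mode at exactly one point $y_* = \frac{3}{25} < \frac18$. There the four temporal frequencies are in the ratio $2:2:1:3$, and the resonance reflects the identities
\[
 2 + 2 - 1 = 3, \qquad 2^2 + 2^2 + 1^2 = 3^2.
\]
The resonance creates the missing fast wave when $C_1 a^2 e^{-i\beta\nu} \approx 1$, for certain constants $C_1 \neq 0$ and $\beta > 0$. This equation can be solved for $(a,\nu)$ whatever the sign of the curvature.

\medskip

\noindent {\it The degree argument.} We derive this relation as an a priori estimate along a homotopy that replaces the nonlinearity by a source concentrated at $iy_*$. At the linear end of the homotopy the degree can be computed, and it is non-zero.

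\medskip

\noindent {\it Organization of the paper.} Section~\ref{sec:prelim} contains notation and a lemma on oscillatory integrals. The profile equation and its linear part are described in Section~\ref{sec:profile}. The a priori estimate is proved in Section~\ref{sec:apriori}, and Theorem~\ref{thm:main} is deduced from it in Section~\ref{sec:degree}.

\section{Preliminaries} \label{sec:prelim}

\noindent {\it Notation and conventions.} For a holomorphic function $f$ we write $f^*(\xi) = \overline{f(\bar\xi)}$. We fix a large absolute constant $R \geq 2500$. The large parameter is $\nu_0$, and we always assume $|\nu - \nu_0| \leq M$ for a fixed constant $M$. We set
\[
 h = \nu_0^{-1}, \qquad \eta = \nu^{-1/4}, \qquad D = \{ \xi \in \C : |\xi| < R, \ \Re \xi > -h \}.
\]
Note that $\nu h = 1 + O(\nu^{-1})$ and $\nu \eta^4 = 1$. Implicit constants may depend on $\Lambda$, $R$ and $M$. The symbol $o(1)$ refers to $\nu_0 \to \infty$ and is uniform in all other parameters.

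\medskip

\noindent {\it Function spaces.} Let $\cH^k$ be the Banach space of holomorphic functions on $D$ whose derivatives up to order $k$ are continuous on $\overline{D}$. On $\cH^1$ we use the norm
\[
 \|U\| = \sup_D |U| + h \sup_D |U'|.
\]
Since $D$ is bounded and convex, the embeddings $\cH^{k+1} \hookrightarrow \cH^k$ are compact.

\medskip

\noindent {\it Oscillatory integrals.} In the next lemma the interval $J$ and the function $w$ may depend on $\nu$.

\begin{lem} \label{lem:osc}
Let $\psi$ be real-valued and analytic near a compact interval $I$, let $J \subset I$ be an interval, and let $w \in C^1(J)$.
\begin{itemize}
 \item[(i)] If $\psi$ is not constant, $|w| \lesssim 1$ and $|w'| \lesssim \nu^{1/2}$, then $\int_J e^{-i\nu\psi} w \, dy = o(1)$.
 \item[(ii)] If $\psi'$ has exactly one zero $y_*$ in $I$, this zero is simple, $\|w'\|_{L^1} \lesssim 1$ and $\|w\|_{L^\infty} = o(1)$, then $\nu^{1/2} \int_J e^{-i\nu\psi} w \, dy = o(1)$.
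\end{itemize}
\end{lem}

\begin{proof}
For (i), remove the $\rho$-neighborhoods of the finitely many zeros of $\psi'$ and integrate by parts on the rest. This gives $O(\rho) + O_\rho(\nu^{-1/2})$ for every $\rho > 0$. For (ii), let $K \geq 1$. The set $|y - y_*| \leq K \nu^{-1/2}$ contributes $O(K \|w\|_{L^\infty})$. Integration by parts bounds the contribution of its complement by $O(K^{-1})$. Since $K$ is arbitrary, the claim follows.
\end{proof}

\section{The profile equation} \label{sec:profile}

A wave map into a totally geodesic surface is a wave map into $N$. By (H) it therefore suffices to solve
\begin{equation} \label{equ:wm_u}
 (-\partial_t^2 + \Delta) u = g(|u|^2) \, \bar{u} \, \partial_\alpha u \, \partial^\alpha u, \qquad g = -\Lambda'/\Lambda.
\end{equation}
Here $g$ is holomorphic near $0$ and $g(0) \neq 0$. We insert \eqref{equ:ansatz}, denote the argument of $U$ by $\xi$, and put
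\[
 Q = \nu^{-1} U', \qquad P = 2\xi Q - iU, \qquad V = U^*, \qquad \delta = \nu/d.
\]
Up to the common factor $(1-t)^{i\nu}$, the quantities $(1-t) u_t$, $(1-t)^2 u_{tt}$ and $(1-t)^2 \Delta u$ equal $\nu P$, $\nu(2\xi P' - i\nu P + P)$ and $\nu^2 Q + 2\delta\nu\xi Q'$, respectively. Since $V = \overline{U}$ on the real axis, \eqref{equ:wm_u} becomes
\begin{equation} \label{equ:profile_P}
 2\xi P' - 2\delta\xi Q' = \nu Q + (i\nu - 1) P + \nu g(UV) V (P^2 - 2\delta\xi Q^2).
\end{equation}
Using $P' = 2Q + 2\xi Q' - i\nu Q$, we rewrite this as
\begin{equation} \label{equ:profile}
 LU - 2\delta\xi Q' = \cN(U) - 2\delta\nu\xi g(UV) V Q^2,
\end{equation}
where
\[
 LU = 4\xi^2 Q' - \nu \bigl( (1 + 4i\xi) Q + U \bigr) + 6\xi Q - iU, \qquad \cN(U) = \nu g(UV) V P^2.
\]
The limit equation for $d = \infty$ is $LU = \cN(U)$.

\begin{lem} \label{lem:invertible}
The operator $L \colon \cH^2 \to \cH^0$ is an isomorphism.
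\end{lem}

\begin{proof}
The map $U \mapsto U''$ from $\cH^2$ to $\cH^0$ has index $2$. Multiplication by $\xi^2$ on $\cH^0$ has index $-2$, because $0 \in D$. The lower order terms are compact, so $L$ is Fredholm of index $0$. If $U = \sum a_n \xi^n$ solves $LU = 0$, then
\[
 \nu (n+1) a_{n+1} = (2n - i\nu)(2n + 1 - i\nu) a_n.
\]
This series has radius of convergence zero unless $a_0 = 0$, in which case $U = 0$.
\end{proof}

\subsection{The four modes}

For $\mathbf{x} = (U,Q)$ the equation $LU = F$ reads
\begin{equation} \label{equ:system}
 \mathbf{x}' = (\nu A + B) \mathbf{x} + \frac{1}{4\xi^2} \begin{pmatrix} 0 \\ F \end{pmatrix}, \qquad
 A = \begin{pmatrix} 0 & 1 \\ \frac{1}{4\xi^2} & \frac{1+4i\xi}{4\xi^2} \end{pmatrix}, \quad
 B = \begin{pmatrix} 0 & 0 \\ \frac{i}{4\xi^2} & -\frac{3}{2\xi} \end{pmatrix}.
\end{equation}
The vector $\mathbf{x}^* = (V, Q^*)$ solves the starred system. The eigenvalues of $A$ and $A^*$ are
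\[
 p_{1,2} = \Bigl( \frac{1 \mp \sqrt{1+8i\xi}}{4\xi} \Bigr)^2, \qquad p_{3,4} = \Bigl( \frac{1 \mp \sqrt{1-8i\xi}}{4\xi} \Bigr)^2.
\]
The slow eigenvalues $p_1, p_3$ are holomorphic near $0$, where they equal $-1$. Away from $0$ and $\pm \frac{i}{8}$ we diagonalize by writing
\begin{equation} \label{equ:diag}
 \mathbf{x} = u_1 (1,p_1) + u_2 (1,p_2), \qquad \mathbf{x}^* = u_3 (1,p_3) + u_4 (1,p_4).
\end{equation}
The linear part of the equation for $u_j$ is $u_j' = (\nu p_j + b_j) u_j$ plus an off-diagonal term. Both $b_j$ and the off-diagonal coefficient are independent of $\nu$. One finds
\begin{equation} \label{equ:b1}
 b_1 = \frac{i - 6\xi p_1 - 4\xi^2 p_1'}{4\xi^2 (p_1 - p_2)}, \qquad b_3 = b_1^*,
\end{equation}
and these are holomorphic near $0$ as well. The source $F$ enters the equation for $u_2$ with the non-zero factor $1/(4\xi^2(p_2 - p_1))$.

On the imaginary axis we write $p_j(iy) = -\lambda_j(y)$. With $\alpha = \sqrt{1-8y}$ and $\tilde\alpha = \sqrt{1+8y}$,
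\[
 \lambda_{1,2} = \Bigl( \frac{1 \mp \alpha}{4y} \Bigr)^2, \qquad \lambda_{3,4} = \Bigl( \frac{\tilde\alpha \mp 1}{4y} \Bigr)^2.
\]
The frequencies $\lambda_3, \lambda_4$ are real and distinct for all $y > 0$. For $y > \frac18$ the frequencies $\lambda_1, \lambda_2$ are non-real and conjugate, while
\begin{equation} \label{equ:order}
 0 < \lambda_3 < \lambda_1 < 4 < \lambda_2 < \lambda_4 \qquad \text{for } 0 < y < \tfrac18.
\end{equation}

\subsection{Resonances}

The nonlinear system for $X = (\mathbf{x}, \mathbf{x}^*)$ is invariant under $X \mapsto (e^{i\theta} \mathbf{x}, e^{-i\theta} \mathbf{x}^*)$. We call a polynomial vector field \emph{admissible} if it commutes with this action. An admissible monomial of degree $2n+1$ in the equation for $u_j$ has $n+1$ factors from the block containing $u_j$ and $n$ factors from the other block. Its \emph{mismatch} is the sum of the $\lambda_k$ over its factors $u_k$, minus $\lambda_j$. Set
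\[
 \psi' = 2\lambda_1 + \lambda_3 - \lambda_2, \qquad y_* = \tfrac{3}{25}, \qquad \xi_* = iy_*.
\]
Note that $\lambda_2(y_*) = \frac{25}{4}$.

\begin{lem} \label{lem:resonances}
The mismatches of admissible monomials have the following properties.
\begin{itemize}
 \item[(i)] On $(0,\frac18)$, the only cubic mismatch with a zero is $\psi'$, which belongs to $u_1^2 u_3$ in the equation for $u_2$. Its only zero is $y_*$, and this zero is simple.
 \item[(ii)] No quintic mismatch vanishes identically on a subinterval of $(0,\frac18)$.
 \item[(iii)] No mismatch of degree at least $3$ vanishes at $y = \frac18$.
\end{itemize}
\end{lem}

\begin{proof}
A mismatch is positive whenever one of the factors has frequency at least $\lambda_j$. By \eqref{equ:order}, the remaining cubic cases are $\psi'$ and $2\lambda_3 + \lambda_l - \lambda_4$ with $l \in \{1,2\}$. Since $\alpha^2 + \tilde\alpha^2 = 2$ and $\alpha < 1 < \tilde\alpha$,
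\[
 \psi' = \frac{2 - 3\alpha - \tilde\alpha}{8y^2}, \qquad 2\lambda_3 + \lambda_l - \lambda_4 \leq 2\lambda_3 + \lambda_2 - \lambda_4 = \frac{2 + \alpha - 3\tilde\alpha}{8y^2} < 0.
\]
The numerator of $\psi'$ has derivative $12/\alpha - 4/\tilde\alpha > 0$. It vanishes at $y_*$, where $\alpha = \frac15$ and $\tilde\alpha = \frac75$. This proves (i).

The remaining quintic cases are $3\lambda_1 + 2\lambda_3 - \lambda_2$ and $3\lambda_3 + \lambda_l + \lambda_{l'} - \lambda_4$ with $l, l' \in \{1,2\}$. As $y \to 0$ we have $\lambda_1, \lambda_3 \to 1$, $\lambda_2 \sim \frac{1}{4y^2}$ and $\lambda_4 - \lambda_2 \sim \frac{2}{y}$. Hence these analytic functions are all unbounded, which gives (ii).

At $y = \frac18$ we have $\lambda_1 = \lambda_2 = 4$ and $\lambda_{3,4} = 12 \mp 8\sqrt2$. The only remaining case is $4n + (n+1)\lambda_3 - \lambda_4$, which is irrational.
\end{proof}

\section{The a priori estimate} \label{sec:apriori}

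We introduce the entire function
\[
 G(\xi) = \exp\Bigl( -\tfrac{25}{4} \nu (\xi - \xi_*) + \tfrac{\nu}{R} (\xi - \xi_*)^2 \Bigr),
\]
which satisfies
\begin{equation} \label{equ:G}
 |G(x+iy)| \lesssim \exp\bigl( -5\nu x - \tfrac{\nu}{R} (y - y_*)^2 \bigr) \qquad \text{on } \overline{D}.
\end{equation}
The following proposition is the main step in the proof of Theorem~\ref{thm:main}.

\begin{prop} \label{prop:apriori}
There exist $C_1, C_2 \in \C \setminus \{0\}$, $\beta > 0$ and $\gamma \in \R$, all independent of $M$, such that the following holds for large $\nu_0$. Let $\tau \in [0,1]$ and let $a, m \in \C$ with $|a|, |m| \leq M$. Suppose that $U \in \cH^2$ satisfies
\begin{equation} \label{equ:homotopy}
 LU = \tau \cN(U) + m \nu^{1/4} G, \qquad U(0) = \eta a, \qquad \|U\| \leq \nu_0^{-1/20}.
\end{equation}
Then
\begin{equation} \label{equ:improved}
 \|U\| \lesssim \nu^{-1/12}, \qquad |U(R)| + |Q(R)| \lesssim e^{-\nu/3},
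\end{equation}
and
\begin{equation} \label{equ:balance}
 a = \tau C_1 e^{-i\beta\nu} |a|^2 a + C_2 e^{i\gamma\nu} m + o(1).
\end{equation}
\end{prop}

Throughout this section $U$ is as in \eqref{equ:homotopy}. We follow $X = (\mathbf{x}, \mathbf{x}^*)$ up the line $\xi = -h + iy$ in three lemmas, and prove the proposition at the end of the section. By \eqref{equ:G}, for $y \geq 0$ the source $G^*$ is exponentially small on this line, and so is $G$ away from $y_*$. Such terms are absorbed into the errors below.

Near the segment $i(0,\frac18)$ we define
\[
 E_j(\xi) = \exp \int^\xi (\nu p_j + b_j), \qquad \Theta_j(y) = \int^y \lambda_j.
\]
The integrals start at $0$ for $j = 1,3$. For $j = 2,4$ they start at $\xi_*$ and at $y_*$, respectively. Since $\nu h = 1 + O(\nu^{-1})$, we have
\begin{equation} \label{equ:E}
 E_j(-h+iy) = \bigl( e_j(y) + O(\nu^{-1}) \bigr) e^{-i\nu\Theta_j(y)}
\end{equation}
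locally uniformly in $0 < y < \frac18$, with smooth non-vanishing functions $e_j$ independent of $\nu$. For $j = 1,3$ this holds up to $y = 0$.

\subsection{The singular point}

\begin{lem} \label{lem:origin}
There is $y_0 \in (0, y_*/2)$, depending on $M$, such that for $\xi = -h+iy$ with $0 \leq y \leq y_0$,
\[
 \mathbf{x} = \eta a E_1 \, (1,p_1) + O(\eta^3), \qquad \mathbf{x}^* = \eta \bar{a} E_3 \, (1,p_3) + O(\eta^3).
\]
\end{lem}

\begin{proof}
{\it Step 1: An approximate slow manifold.} The graph $Q = \cQ(\xi,U,V)$, together with its starred counterpart $Q^* = \cQ^*$, is invariant under the system without the source $G$ if
\[
 4\xi^2 \bigl( \nu^{-1} \partial_\xi \cQ + \cQ \, \partial_U \cQ + \cQ^* \partial_V \cQ \bigr)
 = (1+4i\xi) \cQ + U + \tau g(UV) V (2\xi\cQ - iU)^2 + \nu^{-1} (iU - 6\xi\cQ).
\]
Give $U$ and $V$ weight $1$ and $\nu^{-1}$ weight $4$. We solve by increasing weight with monomials $\nu^{-k} U^{n+1} V^n$, starting from $p_1 U$. Each new coefficient appears multiplied by $1 + O(\xi)$, so it is determined and holomorphic near $0$. We stop at weight $9$. For $|U|, |V| \lesssim \eta$ the equation then holds up to $O(\eta^{11})$, and
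\[
 \cQ = (p_1 + \nu^{-1} b_1) U + q_3(\xi) U^2 V + q_5(\xi) U^3 V^2 + O(\eta^7),
\]
with the same $b_1$ as in \eqref{equ:b1}.

\medskip

{\it Step 2: The fast variables.} Let $Z = Q - \cQ(\xi,U,V)$. The equation at $\xi = 0$ gives $Z(0) = O(\eta^{11})$. We reach the point $-h+iy$ along the ray from $0$ if $y \leq h$. If $y > h$, we follow the ray to $-h+ih$ and then the vertical line. On these paths $|E_1|$ and $|E_3|$ are bounded above and below. We make the bootstrap assumptions
\[
 |U| + |V| \leq K\eta, \qquad z := |Z| + |Z^*| \leq \eta^7,
\]
where $K$ is a large multiple of $M$. Subtracting the invariance equation from the equation for $Q$, and using $p_1 + p_2 = (1+4i\xi)/(4\xi^2)$, we get
\begin{equation} \label{equ:Z}
 Z' = \nu p_2 Z + \nu \frac{k_1(\xi)}{\xi} UV Z + \nu k_2(\xi) U^2 Z^* + O(\eta^7 |\xi|^{-2}),
\end{equation}
with $k_1, k_2$ holomorphic near $0$. The function $Z^*$ satisfies the starred equation. Both coupling coefficients are $O(\nu^{1/2} |\xi|^{-1})$.

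For $j = 2,4$, on a ray with direction $e^{i\theta}$ and $\cos\theta \leq -2^{-1/2}$, we have $\Re(\nu p_j e^{i\theta}) \leq -c\nu|\xi|^{-2}$. This dominates the coupling, so $z \lesssim \eta^{11}$ on the rays. On the vertical part, for small $y_0$,
\[
 \Re(i\nu p_j) = -\frac{\nu h y}{2|\xi|^4} + O(|\xi|^{-2}) \leq -c y^{-3}.
\]
This dominates the coupling for $h \leq y \leq \nu^{-1/3}$, and there we obtain
\begin{equation} \label{equ:z}
 \frac{dz}{dy} \leq -c y^{-3} z + C \eta^7 y^{-2}.
\end{equation}
For $\nu^{-1/3} \leq y \leq y_0$ we remove the coupling by passing to
\[
 \tilde{Z} = Z - \frac{k_1}{\xi (p_1 + p_3)} UV Z - \frac{k_2}{2p_1 + p_4 - p_2} U^2 Z^*.
\]
Here $p_1 + p_3 = -2 + O(\xi)$ and $p_4 - p_2 = -2i/\xi + O(1)$, so $|\tilde{Z} - Z| \lesssim \nu^{-1/6} z$. Moreover, $(UV)' = \nu(p_1+p_3) UV + O(1)$ and $(U^2)' = 2\nu p_1 U^2 + O(1)$. Inserting \eqref{equ:Z}, we find that the largest new term has size $(\eta^2/|\xi|)(\nu\eta^2/|\xi|) z = z |\xi|^{-2}$. Therefore
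\[
 \tilde{Z}' = \nu p_2 \tilde{Z} + O(\eta^7 |\xi|^{-2}),
\]
and $|\tilde{Z}| + |\tilde{Z}^*|$ satisfies \eqref{equ:z}. Altogether $z \lesssim y_0 \eta^7$. This improves the second bootstrap assumption if $y_0$ is small.

\medskip

{\it Step 3: The slow variables.} Since $U' = \nu(\cQ + Z)$, we now have
\[
 U' = (\nu p_1 + b_1) U + \nu q_3 U^2 V + \nu q_5 U^3 V^2 + O(\eta^3).
\]
The two monomials are removed by a substitution $\tilde{U} = U + n_3(\xi) U^2 V + n_5(\xi) U^3 V^2$, the divisors being $p_1 + p_3$ and $2(p_1 + p_3)$. Thus $\tilde{U}' = (\nu p_1 + b_1) \tilde{U} + O(\eta^3)$, and so $U = \eta a E_1 + O(\eta^3)$. In the same way $V = \eta \bar{a} E_3 + O(\eta^3)$. This closes the bootstrap. Finally, $Q = p_1 U + O(\eta^3)$ and $Q^* = p_3 V + O(\eta^3)$.
\end{proof}

\subsection{Passage through the resonance}

Fix $0 < \sigma < \frac18 - y_*$ so small that no admissible mismatch of degree between $3$ and $41$ vanishes for $|y - \frac18| \leq \sigma$. This is possible by Lemma~\ref{lem:resonances}(iii). Set
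\[
 y_1 = \tfrac18 - \sigma, \qquad y_2 = \tfrac18 + \tfrac{\sigma}{2}, \qquad y_3 = \tfrac18 + \sigma, \qquad \psi = 2\Theta_1 + \Theta_3 - \Theta_2.
\]
From now on we regard functions on the line $\xi = -h+iy$ as functions of $y$.

\begin{lem} \label{lem:passage}
We have $|X| \lesssim \eta$ on $[y_0,y_1]$. Moreover, there are non-zero constants $\kappa_1, \kappa_2, \kappa_3$, independent of $M$, such that
\begin{align*}
 u_1(y_1) &= \eta \bigl( \kappa_1 a + o(1) \bigr) e^{-i\nu\Theta_1(y_1)}, \\
 u_2(y_1) &= \eta \bigl( \tau \kappa_2 e^{-i\nu\psi(y_*)} |a|^2 a + \kappa_3 m + o(1) \bigr) e^{-i\nu\Theta_2(y_1)}.
\end{align*}
\end{lem}

\begin{proof}
We work on an interval starting at $y_0$ on which $|X| \leq K\eta$, with $K$ to be chosen. By Lemma~\ref{lem:resonances}(i), a substitution $\tilde{u}_j = u_j + (\text{cubic terms})$ with bounded holomorphic coefficients removes every cubic monomial except $u_1^2 u_3$ in the equation for $u_2$. The coefficient of that monomial is
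\[
 \nu\tau \, \frac{g(0) (2\xi p_1 - i)^2}{4\xi^2 (p_2 - p_1)} = \nu\tau \, \frac{g(0) p_1}{4\xi^2 (p_2 - p_1)},
\]
and the fraction does not vanish. The substitution alters the admissible quintic terms, which have size $\nu\eta^5 = \eta$. It also produces errors of size $O(\eta^3) + O(\eta^2 \nu^{1/4} |G|)$.

Put $\tilde{u}_j = \eta c_j E_j$. By \eqref{equ:E},
\begin{equation} \label{equ:c}
 \frac{dc_j}{dy} = \delta_{j2} \, \tau \nu^{1/2} f(y) e^{-i\nu\psi} c_1^2 c_3 + m \nu^{1/2} f_j(y) e^{i\nu\Theta_j} G + S_j + \rho_j.
\end{equation}
The functions $f, f_1, f_2$ are smooth, non-vanishing and independent of $\nu$ and $M$, and $f_3 = f_4 = 0$. The error $\rho_j$ is bounded and is $o(1)$ in $L^1$. The term $S_j$ collects the off-diagonal linear terms and the quintic terms. It is a finite sum of monomials in the $c_k$, each multiplied by a bounded smooth coefficient and by a factor $e^{-i\nu\varphi(y)}$. Every phase $\varphi$ is real analytic and non-constant, by \eqref{equ:order} and Lemma~\ref{lem:resonances}(ii). By Lemma~\ref{lem:origin},
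\[
 (c_1,c_2,c_3,c_4)(y_0) = (a, 0, \bar{a}, 0) + o(1).
\]

Equation \eqref{equ:c} gives $|dc_j/dy| \lesssim \nu^{1/2}$. Hence the primitives of the $S_j$ are $o(1)$ by Lemma~\ref{lem:osc}(i). Next, $G$ equals
\[
 \exp\bigl( -\tfrac{25}{4} i\nu (y - y_*) - \tfrac{\nu}{R} (y - y_*)^2 \bigr)
\]
times a factor that converges in $C^1$ to a non-vanishing function. Since $\lambda_1 < 4$, an integration by parts shows that the source contributes $O(\nu^{-1/2})$ to $c_1$. Therefore, uniformly in $y$,
\[
 c_1 = a + o(1), \qquad c_3 = \bar{a} + o(1), \qquad c_4 = o(1).
\]
Since $\nu^{1/2} \|G\|_{L^1} \lesssim 1$, the derivatives of $c_1$ and $c_3$ are bounded in $L^1$. We may thus apply Lemma~\ref{lem:osc}(ii) to $w = f \, (c_1^2 c_3 - |a|^2 a)$, and we obtain
\[
 c_2(y) = \tau |a|^2 a \, \nu^{1/2} \int_{y_0}^y f e^{-i\nu\psi} + m \, \nu^{1/2} \int_{y_0}^y f_2 e^{i\nu\Theta_2} G + o(1).
\]
Both terms are bounded independently of $K$, the first by van der Corput's lemma. This closes the bootstrap when $K$ is large.

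Now take $y = y_1$. By stationary phase, the first integral times $\nu^{1/2} e^{i\nu\psi(y_*)}$ has a non-zero limit. In the second integral we substitute $y = y_* + \nu^{-1/2} s$ and use $\Theta_2(y_*) = 0$ and $\Theta_2'(y_*) = \frac{25}{4}$. After multiplication by $\nu^{1/2}$, it converges to a non-zero multiple of
\[
 \int_\R \exp\bigl( \tfrac{i}{2} \lambda_2'(y_*) s^2 - \tfrac{1}{R} s^2 \bigr) \, ds \neq 0.
\]
Neither limit depends on $y_0$. The lemma follows from \eqref{equ:E}.
\end{proof}

\subsection{The turning point}

Here we use the assumed bound on $\|U\|$ for the first time.

\begin{lem} \label{lem:turning}
On $[y_1,y_2]$ we have $|\mathbf{x}| \lesssim \nu^{-1/12}$ and $|\mathbf{x}^*| \lesssim \eta$. Moreover, for a non-zero constant $\kappa_4$ independent of $M$,
\[
 u_2(y_1) = \kappa_4 \exp\Bigl( i\nu \int_{y_1}^{1/8} (\lambda_2 - \lambda_1) \Bigr) u_1(y_1) + o(\eta).
\]
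\end{lem}

\begin{proof}
{\it Step 1: Removing the nonlinearity.} On $[y_1,y_3]$, up to an exponentially small error, the system has the form $\partial_\xi X = (\nu\cA + \cB) X + \nu \cP(\xi,X)$. Here $\cA = \operatorname{diag}(A,A^*)$, $\cB = \operatorname{diag}(B,B^*)$, and $\cP = O(|X|^3)$ has an admissible Taylor series.

On admissible homogeneous polynomials $H$, the operator $H \mapsto D_X H \, \cA X - \cA H$ at $\xi = iy$ has the mismatches as its eigenvalues, up to sign. By continuity this remains true at $y = \frac18$, where $A$ is not diagonalizable. By the choice of $\sigma$, the operator is invertible near the segment $i[y_1,y_3]$ in degrees $3$ to $41$. Proceeding degree by degree, we find admissible polynomials $H_0, H_1 = O(|X|^3)$, holomorphic in $\xi$, with
\begin{align*}
 D_X H_0 \, (\cA X + \cP) - \cA H_0 + \cP &= O(|X|^{42}), \\
 D_X H_1 \, (\cA X + \cP) - \cA H_1 + \partial_\xi H_0 + D_X H_0 \, \cB X - \cB H_0 &= O(|X|^{42}).
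\end{align*}
Since $|X| \lesssim \nu^{-1/20}$, the vector $\tilde{X} = X + H_0 + \nu^{-1} H_1$ satisfies
\begin{equation} \label{equ:linearized}
 \partial_\xi \tilde{X} = (\nu\cA + \cB) \tilde{X} + O(\nu^{-1}).
\end{equation}
By admissibility, each block of $\tilde{X}$ is comparable in size to the corresponding block of $X$. At $y_1$ we have $\tilde{X} = X + O(\eta^3)$. Since $\lambda_3, \lambda_4$ are real and distinct, Gronwall's inequality gives $|\mathbf{x}^*| \lesssim \eta$.

\medskip

{\it Step 2: Reduction to Airy functions.} Let $\mathcal{E} = \exp \frac12 \int_{i/8}^\xi \operatorname{tr}(\nu A + B)$. As in \eqref{equ:E}, on our line $\mathcal{E}$ equals $\exp(-\frac{i\nu}{2} \int_{1/8}^y (\lambda_1 + \lambda_2))$ times a factor with a non-vanishing limit. The sum $\lambda_1 + \lambda_2$ is real, so $|\mathcal{E}| \sim 1$. The substitution $U = \mathcal{E} W$ turns $LU = 0$ into $W_{yy} = \nu^2 F W$, where
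\[
 F = -\frac{1+8i\xi}{64\xi^4} - \frac{1}{16\nu\xi^3} + \frac{3}{16\nu^2\xi^2} = F_0(y) + \nu^{-1} F_1(y) + O(\nu^{-2}), \qquad F_0 = \frac{8y-1}{64y^4}.
\]
The corresponding linear change of variables $(U,Q) \mapsto (W, \nu^{-1} W_y)$ is bounded and has a bounded inverse. We apply it to the first block of $\tilde{X}$ and call the result $\mathbf{W}$. By \eqref{equ:linearized},
\begin{equation} \label{equ:W}
 \frac{d\mathbf{W}}{dy} = \nu \begin{pmatrix} 0 & 1 \\ F & 0 \end{pmatrix} \mathbf{W} + O(\nu^{-1}), \qquad |\mathbf{W}| \lesssim 1.
\end{equation}

The function $F$ is holomorphic in $y$ near $[y_1,y_3]$ and has a simple zero at $\frac18 + O(\nu^{-1})$. Let $\zeta$ be the Langer variable, which vanishes at this zero and solves $\zeta \zeta_y^2 = F$. Then $\zeta = \zeta_0 + \nu^{-1} \zeta_1 + O(\nu^{-2})$, where $\zeta_0$ is real with $\zeta_0' > 0$. The functions
\[
 w_1 = \zeta_y^{-1/2} \operatorname{Ai}(\nu^{2/3} \zeta), \qquad w_2 = \zeta_y^{-1/2} \operatorname{Bi}(\nu^{2/3} \zeta)
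\]
solve a common equation $w_{yy} = (\nu^2 F + O(1)) w$. Hence $\mathbf{w}_k = (w_k, \nu^{-1} \partial_y w_k)$, $k = 1,2$, solve a homogeneous system whose matrix differs from that in \eqref{equ:W} by $O(\nu^{-1})$. Their determinant is $\nu^{-1/3}/\pi$. The asymptotics of the Airy functions~\cite[Chapter 11]{Olver} give
\[
 |\mathbf{w}_1| \sim \mu e^{-\chi}, \qquad |\mathbf{w}_2| \sim \mu e^{\chi}, \qquad
 \mu = (1 + \nu^{2/3} |\zeta_0|)^{-1/4}, \quad \chi = \tfrac23 \nu \max(\zeta_0,0)^{3/2},
\]
where the upper bounds hold on all of $[y_1,y_3]$ and the lower bounds hold at $y_1$ and $y_3$.

We vary the constants, integrating the coefficient of $\mathbf{w}_1$ from $y_1$ and that of $\mathbf{w}_2$ from $y_3$. The resulting kernel is $O(\nu^{1/3} \mu(y) \mu(y'))$, and $\int \mu \lesssim \nu^{-1/6}$. Thus, for some constants $A_1$ and $A_2$,
\[
 \mathbf{W} = A_1 \mathbf{w}_1 + A_2 \mathbf{w}_2 + O(\nu^{-5/6}).
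\]
Evaluating at $y_1$ and $y_3$ gives $|A_2| \lesssim \nu^{1/6} e^{-\chi(y_3)}$. So $A_2 \mathbf{w}_2$ is exponentially small on $[y_1,y_2]$. Since $|\mathbf{W}(y_1)| \lesssim \eta$, we then get $|A_1| \lesssim \nu^{1/6} \eta = \nu^{-1/12}$. This proves the bound for $\mathbf{x}$.

\medskip

{\it Step 3: The ratio of the two modes.} For $y < \frac18$ we have $\sqrt{-F_0} = \frac12 (\lambda_2 - \lambda_1)$. Put $\Phi = \frac{\nu}{2} \int_{y_1}^{1/8} (\lambda_2 - \lambda_1)$. The oscillatory asymptotics of $\operatorname{Ai}$ yield
\[
 \nu^{1/6} \mathbf{w}_1(y_1) = \kappa_+ e^{i\Phi} \bigl( 1, -i\sqrt{-F_0(y_1)} \bigr) + \kappa_- e^{-i\Phi} \bigl( 1, i\sqrt{-F_0(y_1)} \bigr) + o(1)
\]
with constants $\kappa_\pm \neq 0$. When we return to the variables \eqref{equ:diag}, the first term becomes the $u_2$ component and the second becomes the $u_1$ component, up to $o(1)$. The lemma follows with $\kappa_4 = \kappa_+/\kappa_-$.
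\end{proof}

\subsection{Closing the contour}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Lemmas~\ref{lem:passage} and~\ref{lem:turning} give \eqref{equ:balance} with $C_1 = \kappa_2/(\kappa_1\kappa_4)$, $C_2 = \kappa_3/(\kappa_1\kappa_4)$ and
\[
 \gamma = \int_0^{1/8} \lambda_1 - \int_{y_*}^{1/8} \lambda_2, \qquad
 \beta = \psi(y_*) - \gamma = \int_0^{y_*} (\lambda_1 + \lambda_3) + \int_{y_*}^{1/8} (\lambda_2 - \lambda_1) > 0.
\]

It remains to prove \eqref{equ:improved}. Let $-h \pm iy_R$ be the two corners of $D$. On $[y_2,y_R]$ one of the modes $u_1, u_2$ decays and the other grows, both at rates comparable to $\nu$. The nonlinear term in the equation for $\mathbf{x}$ is $O(\nu^{9/10} |\mathbf{x}|)$, which is small compared with these rates. Integrating the decaying mode forward and the growing mode backward, we obtain
\begin{equation} \label{equ:dichotomy}
 |\mathbf{x}(y)| \lesssim e^{-c\nu(y-y_2)} |\mathbf{x}(y_2)| + e^{-c\nu(y_R-y)} |\mathbf{x}(y_R)| + e^{-c\nu}.
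\end{equation}
In particular, $\int_{y_2}^{y_R} \nu |\mathbf{x}| \, dy \lesssim 1$. The nonlinear term in the equation for $\mathbf{x}^*$ is $O(\nu |\mathbf{x}| |\mathbf{x}^*|^2)$, and $\lambda_3, \lambda_4$ are real and distinct. Hence Gronwall's inequality gives $|\mathbf{x}^*| \lesssim \eta$ up to $y_R$. By the definition of $\mathbf{x}^*$, we have now shown that $|\mathbf{x}| \lesssim \eta$ on the whole lower half of the vertical side of $D$, including the lower corner.

Finally, we follow $\mathbf{x}$ counterclockwise along the arc $\xi = Re^{i\theta}$, starting at the lower corner. There $p_1 \neq p_2$ and
\[
 \Re(i\xi p_{1,2}) = -\tfrac12 + O(R^{-1/2}) \leq -\tfrac13,
\]
because $R$ is large. On the arc the source is $O(e^{-\nu})$ by \eqref{equ:G}, and the nonlinear term is again $O(\nu^{9/10} |\mathbf{x}|)$. Therefore
\[
 |\mathbf{x}(Re^{i\theta})| \lesssim \eta \, e^{-\frac{\nu}{4} (\theta + \frac{\pi}{2})} + e^{-\nu}.
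\]
Taking $\theta = 0$ gives the second bound in \eqref{equ:improved}. We also see that $\mathbf{x}$ is exponentially small at the upper corner, so that \eqref{equ:dichotomy} gives $|\mathbf{x}| \lesssim \nu^{-1/12}$ on $[y_2,y_R]$. This bound now holds on all of $\partial D$, and the maximum principle extends it to $D$.
\end{proof}

\section{Degree argument} \label{sec:degree}

In this section we solve the profile equation on $D$, continue the solution along the positive real axis, and complete the proof of Theorem~\ref{thm:main}.

\begin{prop} \label{prop:existence}
There are arbitrarily large $\nu_0$ with the following property. For all sufficiently large $d$, there exist $\nu$ with $|\nu - \nu_0| < \pi/\beta$ and a solution $U \in \cH^2$ of \eqref{equ:profile} with $\delta = \nu/d$ such that
\[
 U(0) > 0, \qquad \|U\| < \nu_0^{-1/20}, \qquad |U(R)| + |Q(R)| \lesssim e^{-\nu/3}.
\]
\end{prop}

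\begin{proof}
Let $a_0 = |C_1|^{-1/2}$. Since $\beta > 0$, there are arbitrarily large $\nu_0$ with $C_1 e^{-i\beta\nu_0} > 0$. On the closure of the rectangle
\[
 \mathcal{R} = \bigl( \tfrac12 a_0, 2a_0 \bigr) \times \bigl( \nu_0 - \tfrac{\pi}{\beta}, \nu_0 + \tfrac{\pi}{\beta} \bigr),
\]
the function $S(a,\nu) = C_1 e^{-i\beta\nu} a^3 - a$ has the single zero $(a_0,\nu_0)$, and this zero is non-degenerate. On $\partial\mathcal{R}$, the modulus of $S$ is bounded below independently of $\nu_0$. Let
\[
 \Omega = \{ U \in \cH^1 : \|U\| < \nu_0^{-1/20} \} \times \mathcal{R}, \qquad m(a,\nu) = C_1 C_2^{-1} e^{-i(\beta+\gamma)\nu} a^3.
\]
We fix $M$ larger than $2a_0$, $\pi/\beta$, $|C_2| + 1$ and $\sup_{\mathcal{R}} |m|$. Identifying $\C$ with $\R^2$, we define $\mathcal{F}_\tau \colon \overline{\Omega} \to \cH^1 \times \R^2$ by
\[
 \mathcal{F}_\tau(U,a,\nu) = \Bigl( U - L^{-1} \bigl( \tau \cN(U) + (1-\tau) m(a,\nu) \nu^{1/4} G \bigr), \ \nu^{1/4} U(0) - a \Bigr).
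\]
By Lemma~\ref{lem:invertible} and the compactness of $\cH^2 \hookrightarrow \cH^1$, this is a homotopy of compact perturbations of the identity in a real Banach space. At any zero of $\mathcal{F}_\tau$, Proposition~\ref{prop:apriori} gives $\|U\| \lesssim \nu^{-1/12}$ and $S(a,\nu) = o(1)$. So for large $\nu_0$ there are no zeros on $\partial\Omega$, and $\mathcal{F}_0$ and $\mathcal{F}_1$ have the same Leray--Schauder degree.

To compute this degree, let $U_\nu = L^{-1}(\nu^{1/4} G)$. For $0 \leq s \leq 1$, we apply Proposition~\ref{prop:apriori} to $sU_\nu$, with $\tau = 0$ and $m = s$. Its hypotheses hold for small $s$. As long as they hold, its conclusions improve them strictly. By continuity they hold at $s = 1$, and therefore
\[
 \|U_\nu\| \lesssim \nu^{-1/12}, \qquad \nu^{1/4} U_\nu(0) = C_2 e^{i\gamma\nu} + o(1).
\]
We deform $\mathcal{F}_0$ in two steps. First we replace $U(0)$ in its second component by $m U_\nu(0)$. Then we shrink the term $m U_\nu$ in its first component to zero. Neither step creates zeros on $\partial\Omega$, and we arrive at the map $(U, S(a,\nu) + o(1))$, whose second component does not depend on $U$. Its degree is $\pm 1$.

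Now fix $\nu_0$ and let $d \to \infty$. The operator on the left-hand side of \eqref{equ:profile} converges to $L$ in the norm of operators from $\cH^2$ to $\cH^0$, uniformly in $\nu$, so it is invertible for large $d$. Thus \eqref{equ:profile}, together with $U(0) = \eta a$, can be written as $\mathcal{F}^{(d)}(U,a,\nu) = 0$, where $\mathcal{F}^{(d)}$ is a compact perturbation of the identity and $\mathcal{F}^{(d)} \to \mathcal{F}_1$ uniformly on $\overline{\Omega}$. By the stability of the degree, $\mathcal{F}^{(d)}$ has a zero in $\Omega$ for all large $d$. Any sequence of such zeros with $d \to \infty$ has a subsequence converging to a zero of $\mathcal{F}_1$. Hence the second bound in \eqref{equ:improved} persists for large $d$, with twice the constant.
\end{proof}

\begin{lem} \label{lem:exterior}
If $\nu_0$ is large and $\delta \leq 1$, the solution in Proposition~\ref{prop:existence} extends to $[0,\infty)$ and satisfies
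\[
 |U| + \xi^{1/2} |P| \lesssim e^{-\nu/6} \qquad \text{for } \xi \geq R.
\]
For each $k$, the functions $(\xi\partial_\xi)^k U$ and $(\xi\partial_\xi)^k P$ are bounded on $[R,\infty)$.
\end{lem}

\begin{proof}
On the real axis, \eqref{equ:profile_P} is equivalent to the system
\[
 U' = \nu Q, \qquad (2\xi - \delta) P' = (i\nu - 1) P + \bigl( \nu + \delta(i\nu - 2) \bigr) Q + \nu g(|U|^2) \overline{U} (P^2 - 2\delta\xi Q^2),
\]
with $Q = (P + iU)/(2\xi)$. Let $Y = |U| + \xi^{1/2} |P|$, so that $|Q| \leq Y/(2\xi)$. The terms $i\nu U/(2\xi)$ and $i\nu P$ do not affect the moduli, and the term $-P$ compensates for the derivative of the weight $\xi^{1/2}$. Hence $Y' \leq 4\nu\xi^{-3/2} Y$ as long as $Y$ is small. Since $R \geq 2500$, this gives
\[
 Y \leq e^{8\nu/\sqrt{R}} \, Y(R) \lesssim e^{-\nu/6}.
\]
The bounds on the derivatives follow by differentiating the system.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
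Given $\varepsilon > 0$, we choose $\nu_0$ in Proposition~\ref{prop:existence} so large that the disk $|u| \leq 2\nu_0^{-1/20}$ lies within distance $\varepsilon/2$ of $p$. Let $d$ be large. By Proposition~\ref{prop:existence} and Lemma~\ref{lem:exterior}, formula \eqref{equ:ansatz} defines a smooth radial solution $u$ of \eqref{equ:wm_u} on $[0,1) \times \R^d$ with $|u| \leq \nu_0^{-1/20}$.

It remains to make the data classical. We multiply $(u,u_t)|_{t=0}$ by $\varphi(r/\rho)$, where $0 \leq \varphi \leq 1$ is smooth, equal to $1$ on $[0,1]$ and supported in $[0,2]$. By Lemma~\ref{lem:exterior}, on each ball of radius $2$ centered in $\{ r \geq \rho - 2 \}$, the new data differ from a constant map at rest by $O(\rho^{-1})$ in every $C^k$ norm. The constants here depend on $k$, $d$ and $\nu$, but not on $\rho$ or on the ball. For large $\rho$, local well-posedness and finite speed of propagation therefore give a smooth solution on $[0,1] \times \{ r \geq \rho - 2 \}$, with modulus at most $2\nu_0^{-1/20}$. By uniqueness it is radial and agrees with $u$ for $\rho - 2 \leq r \leq \rho - 1$.

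Gluing the two solutions yields a smooth radial wave map $\phi$ on $[0,1) \times \R^d$, with classical data and with range in the ball of radius $\varepsilon$ about $p$. On the axis, $u(t,0) = (1-t)^{i\nu} U(0)$. Hence
\[
 |\partial_t \phi(t,0)| = \frac{\nu \, U(0) \, \Lambda(U(0)^2)^{1/2}}{1-t},
\]
which completes the proof.
\end{proof}

\end{document}
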